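\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{label={\textup{(\roman*)}}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ZT}{\mathbb Z/2}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
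\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\trunk}{\operatorname{trunk}}
\newcommand{\eps}{\varepsilon}

\title{Knotted Singular Sets of $\ZT$-Harmonic $1$-Forms for a Fixed Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The singular set of a $\ZT$-harmonic $1$-form can be knotted arbitrarily if the metric may be adapted to the knot. We determine what is possible when the metric is fixed. On any closed oriented three-manifold, a set of knot types occurs in the singular sets of $\ZT$-harmonic $1$-forms of one smooth metric if and only if the trunk is bounded on that set. In particular, every metric excludes infinitely many knots. On the other hand, a single metric can realize all two-bridge knots and their connected sums as components of nondegenerate branching sets, and its space of $\ZT$-harmonic $1$-forms can be infinite dimensional.
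\end{abstract}

\maketitle

\section{Introduction}

$\ZT$-harmonic $1$-forms describe how sequences of $\mathrm{PSL}_2(\CC)$ connections fail to converge \cite{Tau13}, and $\ZT$-harmonic spinors play the same role for generalized Seiberg--Witten equations \cite{HW15}. Their singular sets are unknowns of the problem. Much is known about the size and local structure of these sets \cite{Tau14,Zha,LPZ}. This paper concerns their knotting in dimension three.

\begin{definition}
A \textbf{$\ZT$-harmonic $1$-form} on a connected Riemannian three-manifold $(M,g)$ consists of a closed set $Z\neq M$, a real line bundle $\I\to M\setminus Z$ with structure group $\{\pm1\}$, and a closed and coclosed $\I$-valued $1$-form $v$ on $M\setminus Z$. We require that $|v|$ extend to a locally H\"older continuous function with zero set $Z$, and that $|\nabla v|\in L^2_{\mathrm{loc}}(M)$.

We call $Z$ the \textbf{singular set}. The \textbf{branching set} $\Sigma\subset Z$ consists of the points near which $\I$ is nontrivial. The form is \textbf{nondegenerate} if $\Sigma$ is a smooth link and, near $\Sigma$, we have $v=du$ with
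\[
u=\re(Bz^{3/2})+O(|z|^{5/2}),
\]
where $z$ is a complex normal coordinate and $B$ vanishes nowhere on $\Sigma$.
\end{definition}

Chen, He and Salm asked how far the topology of $\Sigma$ is constrained \cite[Question~1.2]{CHS}. They realized every link in $\RR^3$, and its analogues in higher dimensions, as a nondegenerate branching set for a suitable metric. They also inserted such models into closed manifolds. Chen and He \cite{CH} then realized every knot as a component of a nondegenerate branching set on every closed oriented three-manifold. In these constructions the metric is built for the knot. In the compactness problems that produce the forms, however, the metric is given in advance. This leads to the following question.

\begin{question}\label{q}
Which knots can appear in singular sets of $\ZT$-harmonic $1$-forms for one and the same metric?
\end{question}

The answer involves an invariant introduced by Ozawa \cite{Oza}. Consider the positions of a link $L\subset\RR^3$ in which the height is a Morse function with distinct critical values. The \emph{trunk} of $L$ is the least $k$ such that, in some such position, every horizontal plane meets $L$ in at most $k$ points. We regard a knot or link type as lying in a three-manifold by placing it in a ball.

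\begin{theorem}\label{thm:main}
Let $M$ be a closed connected oriented three-manifold, and let $\mathcal S$ be a set of knot types. The following are equivalent.
\begin{enumerate}
\item The trunk is bounded on $\mathcal S$.
\item There is a smooth metric $g$ on $M$ such that each knot in $\mathcal S$ is isotopic to a component of the branching set of some nondegenerate $\ZT$-harmonic $1$-form on $(M,g)$.
\item There is a smooth metric $g$ on $M$ such that each knot in $\mathcal S$ is isotopic to a smooth knot contained in the singular set of some $\ZT$-harmonic $1$-form on $(M,g)$.
\end{enumerate}
\end{theorem}

The implication (ii)$\Rightarrow$(iii) is trivial. The implication (iii)$\Rightarrow$(i) is an a priori estimate, which needs no assumption on the regularity of the singular set.

\begin{theorem}\label{thm:bound}
For each closed connected oriented Riemannian three-manifold $(M,g)$ there is a constant $C(M,g)$ with the following property. If a smooth knot $K$ lies in a ball of $M$ and is contained in the singular set of a $\ZT$-harmonic $1$-form, then $\trunk(K)\le C(M,g)$. If $M=S^3$, the same holds for links.
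\end{theorem}

\begin{remark}
Zhang \cite{Zha} bounded the measure of the singular set. Pardon \cite{Par} and Gromov and Guth \cite{GG} showed that a scale-invariant bound on length already excludes certain knots. Our proof of the bound on the trunk uses more than length. Its main point is that the places where the singular set is far from straight cannot be nested in the pattern of a deep binary tree.
\end{remark}

The implication (i)$\Rightarrow$(ii) says that there is no other obstruction.

\begin{theorem}\label{thm:realize}
Let $M$ be a closed connected oriented three-manifold and let $k\ge2$. There is a smooth metric $g$ on $M$ such that every link of trunk at most $k$ is isotopic to a union of components of the branching set of a nondegenerate $\ZT$-harmonic $1$-form on $(M,g)$.
\end{theorem}

The branching sets in this theorem have further components. This cannot be avoided in general, since a smooth singular set in a homology sphere is never connected \cite{Hay}.

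As an example, a family of torus knots $T(p,q)$, with $p,q\ge2$, occurs for one metric exactly when $\min(p,q)$ is bounded on it. All connected sums of two-bridge knots occur for one metric. Moreover, the space of $\ZT$-harmonic $1$-forms of a fixed smooth metric can be infinite dimensional. See Corollaries~\ref{cor:examples} and~\ref{cor:dimension}.

We prove Theorem~\ref{thm:bound} in Sections~\ref{sec:frequency} and~\ref{sec:sweep} by induction on a drop of the frequency, in the manner of Naber and Valtorta \cite{NV}. Where the frequency is almost constant, we study the distance from the form to a form invariant in one direction. Quantities of this kind appear in \cite{Sim,KW} and \cite[Section~9]{Tau14}, and the idea of following the growth rate of such a remainder is used in \cite{FS}. We show that the growth rate is monotone in the scale, and that it cannot be neutral at two different points at once. This replaces uniqueness of tangent cones, which we do not use. The argument is by compactness, so $C(M,g)$ is not explicit.

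We prove Theorem~\ref{thm:realize} in Sections~\ref{sec:metric} and~\ref{sec:insert}. A link of trunk $k$ is placed in a very thin tube around a line of zeros whose order depends only on $k$. We first make the link a critical set of a harmonic function, and then split each component into two branching circles. Both steps change the metric by an arbitrarily small amount, so they can be repeated for all links in turn. Errors are absorbed into the metric following Calabi \cite{Cal} and Chen, He and Yan \cite{CHY}. Degenerate branching components were split by changes of the metric in \cite{HS,CHY}, and infinitely many ellipses were inserted along a line in \cite{CH}. For nodal sets of ordinary harmonic functions, Koirala \cite{Koi} showed that bounded frequency does not bound the Betti numbers.

\section{Frequency and cylindrical cones}\label{sec:frequency}

This section contains the analysis behind Theorem~\ref{thm:bound}. We first recall the frequency function. We then introduce an excess which measures the failure of translation invariance, and study its growth.

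Throughout, $g$ is a smooth metric on an open set $\Omega\subset\RR^3$, and $\K\subset\Omega$ is compact. We write $B_s(y)$ for geodesic balls and $B(y,s)$ for Euclidean balls. Distances $|y-y'|$ and angles are Euclidean. Vectors of $\RR^3$ are identified with constant vector fields.

\subsection{The frequency function}
For a $\ZT$-harmonic $1$-form $v$, set
\[
H(y,s)=s^{-2}\int_{\partial B_s(y)}|v|^2,\qquad
N_0(y,s)=\frac{1}{sH(y,s)}\int_{B_s(y)}|\nabla v|^2 .
\]
We use the following results of Taubes \cite[Lemmas~3.1--3.3 and~6.4]{Tau14}; see also \cite[Section~1]{LPZ}. Let $\K'\subset\Omega$ be a compact neighbourhood of $\K$. There are constants $r_0,A_0>0$, independent of $v$, such that for $y\in\K'$ and $s\le2r_0$:
\begin{enumerate}[label={\textup{(F\arabic*)}}]
\item The function $N(y,s):=e^{A_0s}(1+N_0(y,s))-1$ is nondecreasing in $s$, and $s\,\partial_s\log H=2N_0+O(s)$.
\item If $y\in Z$, then $N(y,s)\ge\frac12$.
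\item For a constant metric on $\RR^3$, we have $N_0(y,\cdot)\equiv\mu$ if and only if $v$ is homogeneous of degree $\mu$ about $y$.
\end{enumerate}
Here homogeneity refers to the coefficients of $v$. We fix $\Lambda$ and consider only forms with
\begin{equation}\label{eq:Lambda}
N(y,r_0)\le\Lambda\qquad\text{for all }y\in\K'.
\end{equation}
Constants may depend on $g$, $\K$, $\K'$ and $\Lambda$, but not on $v$.

The following compactness statement is standard; compare \cite[Section~4]{Zha}.

\begin{lemma}\label{lem:blowup}
Let $v_i$ satisfy \eqref{eq:Lambda}, let $y_i\in\K$, and let $s_i\to0$. A subsequence of
\[
\tilde v_i(x)=H_i(y_i,s_i)^{-1/2}\,v_i(y_i+s_ix)
\]
converges to a $\ZT$-harmonic $1$-form $v_\infty$ on $\RR^3$ for the constant metric $\lim g(y_i)$. The tensors $\tilde v_i\otimes\tilde v_i$ converge locally uniformly, and smoothly where $v_\infty\ne0$. If $x_i\to x$, then $N_i(y_i+s_ix_i,s_ir)$ converges to the frequency $N_0(x,r)$ of $v_\infty$.
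\end{lemma}

\begin{proof}
By (F1), the $\tilde v_i$ are bounded in $L^2$ on every ball. Hence $\tilde v_i$ is locally bounded and $\nabla\tilde v_i$ is locally bounded in $L^2$ \cite[Lemmas~2.2 and~2.3]{Tau14}. By (F1) and (F2), $|\tilde v_i|$ is locally bounded by a constant times the square root of the distance to its zero set. Together with interior estimates, this gives a uniform local $C^{1/2}$ bound for $|\tilde v_i|$. So a subsequence converges as stated, and the normalization makes the limit nonzero. The rescaled functions $\log H_i$ converge, and they are convex in $\log r$ up to an error tending to zero. Therefore their derivatives converge.
\end{proof}

Arguing by contradiction, we obtain for each $\delta>0$ a constant $c_\delta\in(0,1)$ such that
\begin{equation}\label{eq:continuity}
|N(y,s)-N(y',s)|\le\delta/2\qquad\text{if } y\in\K,\quad s\le c_\delta,\quad |y-y'|\le c_\delta s .
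\end{equation}

\begin{lemma}\label{lem:global}
On a closed connected manifold $(M,g)$ there are $\Lambda,r>0$ such that every $\ZT$-harmonic $1$-form satisfies $N(y,r_0)\le\Lambda$ for all $y\in M$, and has no zero in some ball of radius $r$.
\end{lemma}

\begin{proof}
Normalize $\max|v|=1$. At a maximum point, $H(y,r_0)$ is bounded below, by \cite[Lemma~2.3]{Tau14} and (F1). Suppose that $H(y,r_0)$ is bounded below at some point $y$. Since $H(y,2r_0)$ is bounded above, (F1) bounds $N(y,r_0)$ above, and hence bounds $\int_{B_{r_0/4}(y)}|v|^2$ below. This bounds $H(y',r_0)$ below for all $y'\in B_{r_0/2}(y)$. A bounded number of such steps reaches every point. The last assertion follows from the uniform H\"older bound for $|v|$.
\end{proof}

\subsection{The excess and its linearization}
Consider the quadratic form
\[
Q_{y,s}(e)=\int_{B_s(y)}v(e)^2\Big/\int_{B_s(y)}|v|^2,\qquad e\in\RR^3 .
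\]
Let $D(y,s)^2$ be its least eigenvalue with respect to $g(y)$, and let $e(y,s)$ be a corresponding eigenline. Define the \textbf{excess} $E$ by
\[
E(y,s)^2=D(y,s)^2+s .
\]
The term $s$ serves to dominate the errors caused by the metric.

A form on Euclidean space is \textbf{cylindrical} if it equals $\re(az^\mu dz)$ in orthonormal coordinates $(z,t)\in\CC\times\RR$, with $a\neq0$ and $\mu\in\frac12\ZZ_{>0}$. Its zero set is the axis $\{z=0\}$. On balls centred on the axis, $Q$ has eigenvalues $\frac12,\frac12,0$.

Let $v_\infty$ be homogeneous of degree $\mu>0$ about the origin. Since $v_\infty$ is closed, $\partial_ev_\infty=d(v_\infty(e))$. Thus $v_\infty(e)$ vanishes on a ball about the origin if and only if $v_\infty$ is invariant in the direction $e$. In that case $v_\infty$ is the real part of a square root of a homogeneous holomorphic quadratic differential on the plane, so it is cylindrical. In particular this happens if $v_\infty$ is also homogeneous of degree $\mu$ about a second point.

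By (F1), $Q_{y,s}\le C_RQ_{y,Rs}$ for $R\ge1$. So if the middle eigenvalue of $Q_{y,s}$ is at least $\frac14$, then
\begin{equation}\label{eq:angle}
\angle\big(e(y,s),e(y,Rs)\big)\le C'_R\,E(y,Rs).
\end{equation}

\begin{lemma}\label{lem:linear}
In Lemma~\ref{lem:blowup}, suppose that $v_\infty$ is cylindrical of degree $\mu$, with axis through the origin. Let $R\in[1,\infty]$, and let $\eps_i\to0$ satisfy $E_i(y_i,rs_i)=O(\eps_i)$ for every finite $r\in[1,R]$. Put $\mathcal T=\{\re(bz^\mu):b\in\CC\}$.

After passing to a subsequence, there are $a\ge0$ and a harmonic section $F$ of the line bundle of $v_\infty$ on $B_R(0)$ minus the axis with the following property. If $x_i\to x$, where $x$ lies on the axis and $B_r(x)\Subset B_R(0)$, then
\[
\eps_i^{-2}E_i(y_i+s_ix_i,s_ir)^2\longrightarrow
\E_x(r):=ar+\min_{T\in\mathcal T}\frac{\|F-T\|^2_{L^2(B_r(x))}}{\|v_\infty\|^2_{L^2(B_r(x))}} .
\]
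Moreover,
\begin{equation}\label{eq:series}
\E_x(r)=\sum_{n\in\ZZ}c_n(x)r^n,\qquad c_n(x)\ge0 .
\end{equation}
Here $c_{2j}(x)$ vanishes exactly when the homogeneous component of $F$ of degree $\mu+j$ about $x$ vanishes, taken modulo $\mathcal T$ if $j=0$. If $R<\infty$, then $\E_0(R)\le\liminf\eps_i^{-2}E_i(y_i,Rs_i)^2$.
\end{lemma}

\begin{proof}
Let $e_i$ be a unit vector in $e(y_i,s_i)$, and put $F_i=\tilde v_i(e_i)/\eps_i$. By \eqref{eq:angle}, $F_i$ is bounded in $L^2$ on the rescaled balls of each finite radius $r\le R$.

Let $\sigma_i$ be the matrix $\sqrt{\det g}\,g^{-1}$ evaluated at $y_i+s_ix$. Differentiate the equation $\dv(\sigma_i\tilde v_i)=0$ in the direction $e_i$ and use $d\tilde v_i=0$. Away from the zeros of $\tilde v_i$, this gives
\[
\dv(\sigma_i\,dF_i)=-\eps_i^{-1}\dv\big((\partial_{e_i}\sigma_i)\tilde v_i\big).
\]
We have $\eps_i^{-1}\partial_{e_i}\sigma_i=O(\sqrt{s_i})$, because $s_i=O(\eps_i^2)$. For a cutoff $\chi$ and $\eta>0$, the section $\chi^2\operatorname{sign}(F_i)(|F_i|-\eta)_+$ is supported away from the zeros. Testing with it and letting $\eta\to0$ bounds $dF_i$ in $L^2_{\mathrm{loc}}$. So a subsequence converges smoothly away from the axis to a harmonic section $F$ of locally finite energy. Since $|F_i|$ is locally bounded in $W^{1,2}$, no $L^2$ mass is lost at the axis.

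For $b\perp e_i$ we have $\tilde v_i(e_i+\eps_ib)/\eps_i=F_i+\tilde v_i(b)$. The map $b\mapsto v_\infty(b)$ is an isomorphism from the normal plane of the axis to $\mathcal T$. So the minimizing vectors $b$ stay bounded, and we obtain the stated limit with $a=\lim s_i/\eps_i^2$.

By separation of variables, $F$ is a sum of homogeneous harmonic sections about $x$ whose degrees are nonnegative and lie in $\mu+\ZZ$. They are orthogonal on the spheres about $x$, and $\mathcal T$ consists of sections of degree $\mu$. This gives \eqref{eq:series}. For the last assertion, compare the integrals over the balls of radii $r<R$ and $R$, and let $r\to R$.
\end{proof}

\subsection{Pinched scales}
A \emph{scale} will mean an integer power of $2$. Let $N_*\in[0,\Lambda]$ and $\delta>0$. For $y\in Z\cap\K$ and a scale $s\le\delta^2$, we call $(y,s)$ \textbf{pinched} if
\[
N_*-\delta\le N(y,\delta s)\le N(y,s/\delta)\le N_* .
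\]
Put $\theta(y,s)=E(y,2s)^2/E(y,s)^2$. The \textbf{type} of a pinched pair is
\[
1\ \text{ if }\ \theta<2^{-1/2},\qquad
2\ \text{ if }\ 2^{-1/2}\le\theta<2^{1/2},\qquad
3\ \text{ if }\ \theta\ge2^{1/2}.
\]

\begin{proposition}\label{prop:types}
Let $\eps>0$. For all sufficiently small $\delta$, the following hold for every $v$ and $N_*$.
\begin{enumerate}
\item Let $(y,s)$ have type $1$ or $3$. Then $E(y,s)\le\eps$, and the middle eigenvalue of $Q_{y,s}$ is at least $\frac14$. If $y'\in Z$ and $s/2<|y-y'|\le s$, then $\angle(y'-y,e(y,s))\le\eps$. If $|y-y'|\le\delta s$, then $\angle(e(y,s),e(y',s))\le\eps$.
\item If $(y,s)$ and $(y',2s)$ are pinched and $|y-y'|\le\delta s$, then the type of $(y,s)$ is at most the type of $(y',2s)$.
\item If $s/2<|y-y'|\le s$, then $y$ and $y'$ are not both pinched of type $2$ at all scales in $[\delta s,s/\delta]$.
\end{enumerate}
\end{proposition}

\begin{proof}
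Suppose that one of the statements fails along a sequence $\delta_i\to0$, and apply Lemma~\ref{lem:blowup} at $(y_i,s_i)$. By (F3), the limit $v_\infty$ is homogeneous of degree $\mu=\lim N_{*,i}$. It vanishes at the origin, so $\mu>0$. If $v_\infty$ is not cylindrical, then $E_i(y_i+o(s_i),rs_i)$ has a positive limit independent of $r$, and the ratios $\theta$ tend to $1$.

(i) The ratio stays away from $1$, so $v_\infty$ is cylindrical. All the assertions then follow from the uniform convergence of $\tilde v_i\otimes\tilde v_i$.

(ii) A failure means that $\theta(y_i,s_i)\ge\theta_0>\theta(y_i',2s_i)$ for some $\theta_0\in\{2^{-1/2},2^{1/2}\}$. Again $v_\infty$ must be cylindrical. Apply Lemma~\ref{lem:linear} at the points $y_i'$, with $R=4$ and $\eps_i=E_i(y_i',4s_i)$. We obtain
\[
\E_0(4)\le1\le\theta_0\,\E_0(2),\qquad \theta_0\,\E_0(1)\le\E_0(2).
\]
Hence $\E_0\ne0$ and $\E_0(1)\E_0(4)\le\E_0(2)^2$. By \eqref{eq:series} and the Cauchy--Schwarz inequality, $\E_0(r)=cr^n$ for one integer $n$. The two inequalities then force $2^n=\theta_0$, which is impossible.

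(iii) Now $v_\infty$ is also homogeneous about $x=\lim(y_i'-y_i)/s_i\ne0$. So it is cylindrical, with axis through $0$ and $x$. Since $y_i$ has type $2$ on an ever longer range of scales, Lemma~\ref{lem:linear} applies with $R=\infty$ and $\eps_i=E_i(y_i,s_i)$. Both $\E_0$ and $\E_x$ satisfy
\[
2^{-1/2}\E(r)\le\E(2r)\le2^{1/2}\E(r)\qquad\text{at all scales }r .
\]
Letting $r\to0$ and $r\to\infty$ in \eqref{eq:series}, we see that both functions are constant. Thus $a=0$, and $F$ is homogeneous of degree $\mu$ about both $0$ and $x$. It follows that $F$ is invariant along the axis, so $F\in\mathcal T$. This contradicts $\E_0(1)=1$.
\end{proof}

\section{Sweepouts of the singular set}\label{sec:sweep}

In this section we define a rank for subsets of $\RR^3$. We show that a link of bounded rank has bounded trunk, and then that curves in the singular set have bounded rank.

\subsection{Sets of bounded rank}
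A \emph{gauge} is a function on $\RR^3$ of one of the two forms
\[
\varphi(y)=\langle y,e\rangle\quad(|e|=1),\qquad\qquad \varphi(y)=\max_i|y_i-p_i|\quad(p\in\RR^3).
\]
It is the maximum of at most six affine functions with unit gradient.

\begin{definition}
Fix $C_*\ge2$. A bounded set $A\subset\RR^3$ has \textbf{rank $0$} if there is a unit vector $e$ with $|y-y'|\le2|\langle y-y',e\rangle|$ for all $y,y'\in A$. It has \textbf{rank at most $n+1$} if there are a gauge $\varphi$ and a function $\rho\colon A\to\RR$, with $\inf\rho>0$, such that $A\cap B(y,\rho(y))$ has rank at most $n$ for every $y\in A$, and
\begin{equation}\label{eq:rank}
|y-y'|\le C_*\big(|\varphi(y)-\varphi(y')|+\rho(y)\big)\qquad\text{for all }y,y'\in A .
\end{equation}
\end{definition}

The rank does not increase on passing to a subset. In this subsection, constants $C$ depend only on $n$ and $C_*$.

Let $A$ have rank at most $n+1$ and positive diameter. We may assume $\rho\le\diam A$. We slice $A$ as follows. The function
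\[
\lambda(t)=\inf_{y\in A}\big(|\varphi(y)-t|+\rho(y)\big)
\]
is $1$-Lipschitz and bounded below by a positive constant. Choose an increasing sequence $(t_j)_{j\in\ZZ}$ with $t_{j+1}=t_j+\lambda_j/10$, where $\lambda_j=\lambda(t_j)$. Put
\[
A_j=\{y\in A:\ t_{j-1}\le\varphi(y)\le t_{j+2}\}.
\]
On $A_j$ we have $|\varphi-t_j|\le\lambda_j/2$, and hence $\rho\ge\lambda_j/2$. Apply \eqref{eq:rank} at a point $y\in A$ with $|\varphi(y)-t_j|+\rho(y)\le2\lambda_j$. We find that
\begin{equation}\label{eq:slices}
\begin{gathered}
\diam A_j\le6C_*\lambda_j,\\
\text{every subset of $A_j$ of diameter less than $\lambda_j/2$ has rank at most $n$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:length}
A set $A$ of rank at most $n$ satisfies $\mathcal H^1(A)\le C\diam A$.
\end{lemma}

\begin{proof}
This is clear in rank $0$. In rank $n+1$, \eqref{eq:slices} and induction give $\mathcal H^1(A_j)\le C\lambda_j=10C(t_{j+1}-t_j)$. Sum over the $j$ for which $[t_j,t_{j+1}]$ meets $\varphi(A)$. The set $\varphi(A)$ has diameter at most $\diam A$, and $\lambda\le\diam A$ on it. So the sum is at most a constant times $\diam A$.
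\end{proof}

Let $L\subset\RR^3$ be a smooth link. We consider convex polytopes $P$ whose boundary meets $L$ transversally, in the interiors of faces. Corners are smoothed without further comment. A \emph{sweepout} of $P$ is a foliation by concentric spheres, which grow from a point of $P\setminus L$ to $\partial P$ and are in Morse position with respect to $L$. Let $c(P)$ be the least number such that some sweepout has all its spheres meeting $L$ in at most $c(P)$ points. If $L$ lies in the interior of $P$, then $\trunk(L)\le c(P)$.

\begin{lemma}\label{lem:glue}
If a plane cuts $P$ into two such polytopes $P_1$ and $P_2$, then
\[
c(P)\le\max\big\{c(P_1),\ |L\cap\partial P_1|+c(P_2)\big\}.
\]
\end{lemma}

\begin{proof}
Let $\Delta$ be the common face. Shrink $P_1$ and $P_2$ slightly, so that they are disjoint, and first sweep out $P_1$. Choose an arc from $\Delta$ to the centre of a sweepout of $P_2$, transverse to its spheres and disjoint from $L$. Push a thin finger from $P_1$ along this arc, and then inflate its tip through the spheres of $P_2$. The resulting spheres are connected sums of $\partial P_1$ with those spheres, so they meet $L$ in at most $|L\cap\partial P_1|+c(P_2)$ points.

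It remains to fill a collar of $\partial P$ and the gap $\Delta\times[0,1]$ between the two polytopes. In the gap, $L$ consists of arcs $\{q\}\times[0,1]$. Widening the finger to all of $\Delta$ passes each of these arcs through one tangency, which lowers the number of intersections by two. In the collar that number is constant.
\end{proof}

\begin{proposition}\label{prop:trunk}
If $L\cap P$ has rank at most $n$ and $|L\cap\partial P|\le m$, then $c(P)\le C(m+1)$. In particular, the trunk of a link is bounded in terms of its rank and $C_*$.
\end{proposition}

\begin{proof}
In rank $0$, a linear function is injective on $L\cap P$. So $L\cap P$ is a trivial tangle and $c(P)\le m$.

Let $A=L\cap P$ be nonempty and of rank at most $n+1$, and slice it as above. Write $\varphi=\max_i\ell_i$ with $\ell_i$ affine. By \eqref{eq:slices} and Lemma~\ref{lem:length}, $\mathcal H^1(A_j)\le C\lambda_j$. By the coarea inequality, there is a generic $\tau_j\in(t_j,t_{j+1})$ such that each plane $\{\ell_i=\tau_j\}$ meets $A_j$ in at most $C$ points.

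The polytopes $P\cap\{\varphi\le\tau_j\}$ increase from the empty set to $P$ in finitely many steps. Pass from the $(j-1)$st to the $j$th by moving one of the planes $\{\ell_i=\tau_{j-1}\}$ at a time. We obtain a chain of convex polytopes, each obtained from the previous one by attaching a convex piece $P'$ along a face. The new faces that occur at this step lie in $\{\tau_{j-1}\le\varphi\le\tau_j\}$, and the part of $A$ in this region lies in $A_{j-1}\cap A_j$. Therefore every polytope of the chain, and every piece $P'$, has at most $m+C$ points of $L$ on its boundary. Also $L\cap P'\subset A_j$.

Using \eqref{eq:slices} and the coarea inequality again, cut $P'$ by at most $C$ generic planes, each meeting $A_j$ in at most $C$ points, so that each cell meets $L$ in a set of diameter less than $\lambda_j/2$. These sets have rank at most $n$. Induction and a bounded number of applications of Lemma~\ref{lem:glue} give $c(P')\le C(m+1)$.

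Finally, apply Lemma~\ref{lem:glue} along the chain, always with $P_2=P'$. The bound in that lemma adds nothing to $c(P_1)$, so the length of the chain does not enter. Hence $c(P)\le C(m+1)$.
\end{proof}

\subsection{The rank of a curve in the singular set}
We return to the setting of Section~\ref{sec:frequency}.

\begin{proposition}\label{prop:rank}
There are $n$ and $C_*$ with the following property. If $v$ satisfies \eqref{eq:Lambda} and $L\subset Z$ is a smooth curve properly embedded in $\Omega$, then $L\cap\K$ has rank at most $n$.
\end{proposition}

\begin{proof}
Let $C_2'$ be the constant in \eqref{eq:angle} for $R=2$. Choose $\eps$ with
\[
2\eps+C_2'\eps\sum_{j\ge0}2^{-j/4}\le\pi/3 .
\]
Take $\delta\in(0,1)$ as in Proposition~\ref{prop:types}, and set $c=\delta c_\delta/8$ and $r_1=\min(\delta,c_\delta,r_0)$. We take $C_*\ge4/(c\delta)$ and $C_*\ge2\diam\K/r_1$. Since $L$ is smooth, there is $\rho_0>0$, depending on $L$, such that subsets of $L\cap\K$ of diameter at most $\rho_0$ have rank $0$.

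Consider the following statement.
\begin{quote}
$\mathrm P(N_*,n)$: if $r\le r_1$, and $A\subset L\cap\K$ satisfies $\diam A\le r$ and $N(y,r)\le N_*$ for all $y\in A$, then $A$ has rank at most $n$.
\end{quote}
It is vacuous for $N_*<0$. We show that $\mathrm P(N_*-\delta/2,n)$ implies $\mathrm P(N_*,n+4)$ for $N_*\in[0,\Lambda]$. This gives $\mathrm P(\Lambda,n)$ with $n\le8\Lambda/\delta+4$. Then $L\cap\K$ has rank at most $n+1$, with $\rho=r_1/2$ and any gauge.

Let $A$ and $r$ be as in $\mathrm P(N_*,\cdot)$. For $y\in A$ and a scale $s\le\delta r$, say that $(y,s)$ has type $0$ if $s\le\rho_0$ or $N(y,\delta s)<N_*-\delta$. Otherwise $(y,s)$ is pinched, and it has type $1$, $2$ or $3$. By (F1) and Proposition~\ref{prop:types}(ii), the type is nondecreasing in $s$. We prove the following by induction on $k\in\{0,1,2,3\}$:
\begin{equation}\label{eq:claim}
\text{if $(y_0,s_0)$ has type at most $k$, then $A'=A\cap B(y_0,cs_0)$ has rank at most $n+k$.}
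\end{equation}
This suffices. Indeed, if $s_0$ is the largest scale not exceeding $\delta r$, then $\rho=cs_0$ and any gauge show that $A$ has rank at most $n+4$.

\medskip
\noindent\textbf{The case $k=0$:} If $s_0\le\rho_0$, then $A'$ has rank $0$. Otherwise \eqref{eq:continuity} gives $N(y,\delta s_0)\le N_*-\delta/2$ on $A'$, and $\diam A'\le\delta s_0$. So $\mathrm P(N_*-\delta/2,n)$ applies.

\medskip
Now let $(y_0,s_0)$ have type exactly $k\ge1$. By Proposition~\ref{prop:types}(ii), every $y\in A'$ has type at most $k$ at the scale $s_0/2$. Let $s(y)\le s_0/2$ be the largest scale at which $y$ has type less than $k$, and put $\rho(y)=c\,s(y)$. Then $\inf\rho>0$, and $A'\cap B(y,\rho(y))$ has rank at most $n+k-1$. Moreover, $y$ has type exactly $k$ at all scales in $(s(y),s_0/2]$. It remains to find a gauge satisfying \eqref{eq:rank}.

\medskip
\noindent\textbf{The cases $k=1,3$:} If $s(y)=s_0/2$ on all of $A'$, any gauge will do. Otherwise fix $y_1\in A'$ of type $k$ at the scale $s_0/2$. Let $e$ be a Euclidean unit vector in $e(y_1,s_0/2)$, and put $\varphi=\langle\cdot,e\rangle$.

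Let $y,y'\in A'$. We may assume $|y-y'|>s(y)$. Let $s$ be the scale with $s/2<|y-y'|\le s$. Then $y$ has type $k$ at all scales from $s$ to $s_0/2$. On this range $E(y,\cdot)\le\eps$, and $E(y,\cdot)$ is monotone and changes by a factor of at least $2^{1/4}$ at each step. Sum \eqref{eq:angle} over the range, and use Proposition~\ref{prop:types}(i) at its two ends. The angle between $y'-y$ and the line $\RR e$ is then at most $\pi/3$. Thus $|y-y'|\le2|\varphi(y)-\varphi(y')|$.

\medskip
\noindent\textbf{The case $k=2$:} Let $p\in A'$ minimize $s(\cdot)$, and put $\varphi(y)=\max_i|y_i-p_i|$. For $y\in A'\setminus\{p\}$, let $s$ be the scale with $s/2<|y-p|\le s$. By the choice of $c$, we have $s/\delta\le s_0/2$. If $\delta s>s(y)$, then both $y$ and $p$ have type $2$ at all scales in $[\delta s,s/\delta]$, contrary to Proposition~\ref{prop:types}(iii). Hence $|y-p|\le s(y)/\delta$ for all $y\in A'$. It follows that
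\[
|y-y'|\le|y-p|+2\varphi(y')\le3s(y)/\delta+2|\varphi(y)-\varphi(y')|,
\]
which gives \eqref{eq:rank}. This proves \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Lemma~\ref{lem:global} provides the bound \eqref{eq:Lambda} for all forms on $(M,g)$, and for their lifts to the universal cover $\widetilde M$.

Suppose first that $\pi_1(M)$ is finite, so that $\widetilde M=S^3$. The knot lifts to a knot of the same type. By Lemma~\ref{lem:global}, the singular set of the lifted form misses one of finitely many fixed open balls in $S^3$. Stereographic projection from the centre of that ball places it in a fixed compact subset of $\RR^3$. Propositions~\ref{prop:rank} and~\ref{prop:trunk} now bound the trunk. When $M=S^3$, this argument applies to links.

Suppose that $\pi_1(M)$ is infinite. Applying Proposition~\ref{prop:rank} and Lemma~\ref{lem:length} in finitely many charts bounds the length of $K$ in terms of $(M,g)$. So some lift of $K$ lies in a fixed compact set $\K\subset\widetilde M$. By geometrization, the prime summands of $M$ are covered by $S^3$, $\RR^3$ or $S^2\times\RR$; see \cite{AFW}. Hence $\widetilde M$ is diffeomorphic to an open subset $\Omega\subset\RR^3$. The ball containing $K$ lifts to $\Omega$, so the lifted knot has the type of $K$ in $\RR^3$, up to a reflection. Propositions~\ref{prop:rank} and~\ref{prop:trunk} apply again.
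\end{proof}

\section{Metric corrections and the background form}\label{sec:metric}

This section provides the tools for Theorem~\ref{thm:realize}. We explain how an approximate solution in a thin tube is made exact by a small change of the metric. We then construct a form with a segment of zeros of high order. An integer $\alpha\ge2$ is fixed throughout, and we write $z=x+iy$.

\subsection{Conductivities}
A metric $g$ determines the positive symmetric tensor density $\sigma=\sqrt{\det g}\,g^{-1}$, which we call its \emph{conductivity}. In dimension three, $g=(\det\sigma)\sigma^{-1}$, so we may work with $\sigma$ instead of $g$. A closed $\I$-valued form $v$ is harmonic if and only if $\dv(\sigma v)=0$. In that case we call $(\sigma,v)$ a \emph{harmonic pair}.

Where $v\neq0$, let $V$ be the vector dual to $v$ in a fixed auxiliary metric. For an $\I$-valued vector density $Y$, the symmetric tensor
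\begin{equation}\label{eq:S}
S(v,Y)=\frac{Y\otimes V+V\otimes Y}{v(V)}-\frac{v(Y)\,V\otimes V}{v(V)^2}
\end{equation}
is single-valued and satisfies $S(v,Y)v=Y$.

We also use the Poincar\'e lemma with compact supports. On a connected open set $W$, a compactly supported density $f$ of integral zero equals $\dv Y$ with $Y$ compactly supported. If $f$ is supported in a fixed compact set, then so is $Y$, and $\|Y\|_{C^\ell}\le C\|f\|_{C^\ell}$. If $f$ has values in a line bundle $\I$ that is nontrivial on $W$, no condition on the integral is needed. To see this, pass to the double cover and take odd parts.

Formula \eqref{eq:S} does not apply at the zeros of $v$. There we use the following lemma.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item Let $U=\mathrm{const}+\frac12\sum_{i=1}^d\pm x_i^2$ near a critical point $(d=3)$ or a critical circle $(d=2)$. Every smooth density $f$ equals $\dv(S\,dU)$ there, with $S$ smooth and symmetric and $\|S\|_{C^\ell}\le C\|f\|_{C^\ell}$.
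\item Let $(\omega,t)\in\CC\times S^1$ be coordinates, and let $E$ be a smooth complex function. Near $\{\omega=0\}$ there is a smooth symmetric $S$ with
\[
\dv(S\,d\re\omega^{3/2})=\re(\omega^{-1/2}E),\qquad \|S\|_{C^\ell}\le C\|E\|_{C^{\ell+3}} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $S=a\sum\pm\partial_i\otimes\partial_i$. Then $\dv(S\,dU)=(d+\sum x_i\partial_i)a$, so we may take $a=\int_0^1s^{d-1}f(sx)\,ds$. For a circle, the coordinate along it is a parameter.

(ii) Write $\partial=\partial/\partial\omega$, and take
\[
S=\tfrac43\big(p\,\partial\otimes\partial+\bar p\,\bar\partial\otimes\bar\partial+m(\partial\otimes\bar\partial+\bar\partial\otimes\partial)\big)
\]
with $p$ complex and $m$ real. Then $\dv(S\,d\omega^{3/2})=\omega^{-1/2}(p+2\omega\partial p+2\omega\bar\partial m)$. Put $p=E+i\omega\bar\partial\psi$ with $\psi$ real. It suffices to solve
\[
i(3+2\omega\partial)\psi+2m=G,\qquad\text{where }\ \bar\partial G=-2\partial E .
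\]
We obtain $G$ from the Cauchy transform, after cutting off $E$. The imaginary part of the equation is $(3+r\partial_r)\psi=\im G$, with $r=|\omega|$. It is solved by $\psi=\int_0^1s^2\im G(s\omega,t)\,ds$. The real part then defines $m$.
\end{proof}

\subsection{Approximate solutions in thin tubes}
Let $(\sigma,v)$ be a harmonic pair on $M$ with nonempty branching set and singular set $Z$. Let $T=\{|z|\le r\}\times\Theta\subset M$ be a tube, where $\Theta$ is a compact interval or a circle with coordinate $t$. Assume that $v=du$ on $T$, and that $du\ne0$ for $z\neq0$.

For small $w>0$, let $(\sigma_w,v_w)$ be harmonic pairs that converge smoothly to $(\sigma,v)$, with $v_w=du_w$ on $T$. Put $\zeta=z/w$. Let $\tilde u_w$ be a function on $T$, or a two-valued function whose branching is confined to a bounded range of $\zeta$. Put $f_w=\dv(\sigma_w\,d\tilde u_w)$.

\begin{definition}\label{def:approx}
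We call $\tilde u_w$ an \textbf{approximate solution of order $J$} if the following hold for some $R$ and some $m\in[0,\alpha]$.
\begin{enumerate}[label={\textup{(\alph*)}}]
\item $\tilde u_w\to u$ smoothly away from the axis, and $\tilde u_w=u_w$ for $t$ in a fixed neighbourhood of $\partial\Theta$.
\item For $|z|\ge Rw$, in the coordinates $(z,t)$,
\[
|d\tilde u_w|\ge C^{-1}|z|^\alpha,\qquad|\partial^\beta\tilde u_w|\le C_\beta|z|^{-|\beta|},\qquad|\partial^\beta f_w|\le C_\beta w^{1/2}|z|^{J-|\beta|}.
\]
\item In the coordinates $(\zeta,t)$ on $\{|\zeta|\le3R\}$, there is a finite disjoint union $\Gamma\subset\{|\zeta|<R\}$ of interior points and circles with the following properties. Away from $\Gamma$, the forms $w^{-m}d\tilde u_w$ converge smoothly to a nowhere vanishing form, and $f_w=O(w^J)$. On a fixed neighbourhood of $\Gamma$, we have $f_w=\dv(S_w\,d\tilde u_w)$ with $S_w$ smooth, symmetric and $O(w^J)$. These bounds hold with all derivatives.
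\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:tube}
Let $\ell\ge0$, and let $\tilde u_w$ be an approximate solution whose order $J$ is large in terms of $\ell$ and $\alpha$. For small $w$ there are harmonic pairs $(\sigma'_w,v'_w)$ on $M$ such that $\sigma_w'\to\sigma$ in $C^\ell$, $v'_w=d\tilde u_w$ on $\{|z|\le r/2\}\times\Theta$, and $v'_w=v_w$ outside $T$. Moreover, $\sigma'_w=\sigma_w$ near every point of $Z\setminus T$.
\end{lemma}

\begin{proof}
We first remove the error in all of $T$. Cut off $S_w$ inside $\{|\zeta|<R\}$ and subtract it from $\sigma_w$. The new error $f'$ vanishes near $\Gamma$ and is $O(w^J)$ on $\{|\zeta|\le3R\}$.

Let $\chi_1(\zeta)$ equal $1$ for $|\zeta|\le2R$ and be supported in $\{|\zeta|<3R\}$. The complement of $\Gamma$ in $\{|\zeta|<3R\}$ is connected. So we can write $\chi_1f'=\dv Y_1+f''$, where $Y_1$ is supported in a fixed compact subset of this complement, $f''$ is a multiple of a fixed bump function supported in $\{R<|\zeta|<2R\}$, and both are $O(w^J)$.

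The density $(1-\chi_1)f'+f''$ vanishes for $|z|\le Rw$. It obeys the last estimate in (b) with $J-3$ in place of $J$. Integrating outwards in the radial direction writes it as $\dv Y_2$, where $Y_2$ vanishes for $|z|\le Rw$ and obeys the same estimate.

Now subtract $S(d\tilde u_w,Y_1+Y_2)$ from the conductivity. Then $d\tilde u_w$ is harmonic on $T$. Dividing by $d\tilde u_w$, changing coordinates and taking $\ell+1$ derivatives cost a power of $w$, or of $|z|$, that depends only on $\ell$ and $\alpha$. So for $J$ large the total correction $S'$ tends to zero in $C^{\ell+1}(T)$. It vanishes for $t$ near $\partial\Theta$.

Let $\chi(z)$ equal $1$ for $|z|\le r/2$ and be supported in $\{|z|<r\}$. On $T$, put
\[
v'_w=d\big(\chi\tilde u_w+(1-\chi)u_w\big),\qquad\sigma''_w=\sigma_w+\chi S',
\]
and extend by $(\sigma_w,v_w)$. The error $\dv(\sigma''_wv_w')$ is supported in $\{r/2\le|z|\le r\}\times\Theta$ and tends to zero in $C^\ell$.

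The set $M\setminus Z$ is connected, since $Z$ has Hausdorff dimension at most one \cite[Theorem~1.3]{Tau14}. So this shell lies in a connected open set $W\Subset M\setminus Z$ on which $\I$ is nontrivial. On $W$ we have $v_w'\to v$ smoothly. Write the error as $\dv Y$, with $Y$ supported in $W$ and small in $C^\ell$, and put $\sigma'_w=\sigma_w''-S(v_w',Y)$.
\end{proof}

\subsection{A segment of zeros of high order}
We say that a harmonic pair has a \textbf{flat segment} if, in some coordinates $(z,t)$ centred at a point of $M$, the pair $(\sigma,v)$ equals $(\Id,d\re z^\alpha)$ up to constant factors. Write $C_r=\{|z|\le r,\ |t|\le r\}$.

Let $\tau$ be one of the polynomials $t-1$, $-t-1$ and $1-t^2$, and put $G=e^{-1/\tau(t+ix)}$. Fix a small $c>0$ and a nonincreasing cutoff $\chi_0$ equal to $1$ on $[0,c]$ and to $0$ on $[2c,\infty)$. Put $\chi=\chi_0(|z|/\tau(t)^2)$ where $\tau(t)>0$, put $\chi=0$ elsewhere, and define
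\[
\Psi_\tau=\chi\re G .
\]

\begin{lemma}\label{lem:cusp}
The function $\Psi_\tau$ is smooth on $C_5$. For small $|\eta|$, the function $\re z^\alpha+\eta\Psi_\tau$ is harmonic for a smooth conductivity $\Id+O(\eta)$, which equals $\Id$ where $\chi=1$ and outside the support of $\chi$. If $\tau=t-1$, then $\partial_t\Psi_\tau>0$ wherever $\chi>0$.
\end{lemma}

\begin{proof}
On the support of $\chi$ we have $1/\tau(t+ix)=1/\tau(t)+O(c)$. So $\chi G$ vanishes to infinite order at the tips $\{z=0,\ \tau=0\}$. The vector field
\[
X=\nabla\re z^\alpha+\eta\big(\partial_x(\chi\im G)\,\partial_t-\partial_t(\chi\im G)\,\partial_x\big)
\]
is divergence-free. By the Cauchy--Riemann equations, it is the gradient of $u=\re z^\alpha+\eta\Psi_\tau$ where $\chi$ is locally constant. Elsewhere $|z|\ge c\tau^2$, so $|du|\ge C^{-1}\tau^{2\alpha-2}$ for small $\eta$. Hence $\Id+S(du,X-\nabla u)$ is smooth and has the required properties. If $\tau=t-1$, then $G$ and $\partial_tG=G/(\tau+ix)^2$ have argument $O(c)$, and $\partial_t\chi\ge0$. This gives the last assertion.
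\end{proof}

\begin{proposition}\label{prop:background}
Every closed connected oriented three-manifold carries a nondegenerate harmonic pair with nonempty branching set and a flat segment.
\end{proposition}

\begin{proof}
By \cite[Theorem~1.5]{CH}, $M$ carries a metric and a nondegenerate $\ZT$-harmonic $1$-form whose branching set is a two-component link. Call this pair $(\sigma_0,v_0)$. Near a point where $v_0\neq0$, take $t$ to be a potential of $v_0$, and take $x,y$ to be Darboux coordinates for $*v_0$ on the space of gradient lines. After multiplying the pair by constants, we have $v_0=dt$ and $\sigma_0v_0=\partial_t$ on $C_5$. We change the pair inside $C_5$.

\medskip
\noindent\textbf{The model:} Let $u_1=\re z^\alpha+\eta(\Psi_{t-1}-\Psi_{-t-1})$ with $\eta>0$ small. By Lemma~\ref{lem:cusp}, $u_1$ is harmonic for a conductivity $\sigma_1$. It satisfies $\partial_tu_1\ge0$, and its critical set is $\gamma=\{z=0,\ |t|\le1\}$. Write $\sigma_1du_1=X_1=\curl Y$.

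\medskip
\noindent\textbf{The closed form:} Choose $m\ge0$ smooth and even in $t$, vanishing exactly on $C_2$, equal to $1$ outside $C_3$, and with $\int_0^3m(z,t)\,dt=3$ for every $z$. Let $\psi$ be a cutoff equal to $1$ on $C_3$ and supported in $C_4$. Put
\[
u=\delta\psi u_1+\int_0^tm(z,t')\,dt' .
\]
Then $u=\delta u_1$ on $C_2$ and $u=t$ outside $C_4$. For small $\delta>0$, we have $\partial_tu>0$ outside $C_2$.

\medskip
\noindent\textbf{The flux:} We have $du(X_1)>0$ on $O\setminus\gamma$ for some open neighbourhood $O\Subset C_3$ of $C_2$. Let $\psi'$ be a cutoff equal to $1$ on $O$ and supported in $C_3$. For small $\eps>0$, the field $\partial_t+\eps\curl(\psi'Y)$ pairs positively with $du$ away from $\gamma$.

Next we remove $\partial_t$ near $\gamma$. Choose a function $\omega(z)\le1$ of integral zero, equal to $1$ near $0$ and supported in $\{|z|\le\delta_1\}$. By scaling, we may write $\omega=\dv_z\lambda$, where the planar field $\lambda$ is supported in the same disc and $|\lambda|\le C\delta_1$. Let $\kappa(t)\in[0,1]$ equal $1$ for $|t|\le\frac54$ and $0$ for $|t|\ge\frac74$. The field
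\[
X=(1-\kappa\omega)\partial_t+\kappa'\lambda+\eps\curl(\psi'Y)
\]
is divergence-free. On $C_2$,
\[
du(X)=(1-\kappa\omega)\partial_tu+\kappa'du(\lambda)+\eps\,du(X_1).
\]
The first term is nonnegative. The second is $O(\delta_1)$ and is supported at a definite distance from $\gamma$. So $du(X)>0$ on $C_5\setminus\gamma$ if $\delta_1$ is small.

\medskip
\noindent\textbf{The metric:} Where $du(X)>0$, the positive tensors $\sigma$ with $\sigma\,du=X$ form a nonempty convex set. Near $\gamma$ this set contains $(\eps/\delta)\sigma_1$, and near $\partial C_5$ it contains $\sigma_0$. A partition of unity gives a conductivity that agrees with these two and satisfies $\sigma\,du=X$. Near the origin, the resulting pair is a flat segment.
\end{proof}

\section{Inserting links of bounded trunk}\label{sec:insert}

We now fix $k$ and set $\alpha=3k+2$. In the first subsection we turn a link of trunk at most $k$ into a critical set near a flat segment. In the second we split a critical circle into two branching circles. In the last we prove Theorem~\ref{thm:realize} and give applications.

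\subsection{Critical links}
A \emph{good critical circle} of a harmonic pair is a circle near which $v=du$, where $u$ is Morse--Bott along the circle and the positive line bundle of its normal Hessian is orientable.

\begin{proposition}\label{prop:critical}
Let $(\sigma,v)$ be a nondegenerate harmonic pair with nonempty branching set and a flat segment. Let $L$ be a link of trunk at most $k$, and let $\ell\ge0$. There is another such pair $(\sigma',v')$, with the same branching set and with $\sigma'$ arbitrarily close to $\sigma$ in $C^\ell$, for which a copy of $L$ consists of good critical circles. This copy lies in an arbitrarily small ball about a point of the flat segment.
\end{proposition}

\begin{proof}
After rescaling, the pair equals $(\Id,d\re z^\alpha)$ on $C_2$. Let $(\sigma_w,v_w)$ be given by Lemma~\ref{lem:cusp} with $\tau=1-t^2$ and $\eta=w^\alpha$. Take $\Theta=[-\frac34,-\frac14]$, and take $r$ so small that $\chi=1$ on $T=\{|z|\le r\}\times\Theta$. On $T$ we then have
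\[
\sigma_w=\Id,\qquad u_w=\re z^\alpha+w^\alpha h(z,t),
\]
where $h$ is harmonic and $\partial_th(0,t)>0$.

Place $L$ in the interior of $\CC\times\Theta$, with coordinates $(\zeta,t)$, so that each level of $t$ meets it in at most $k$ points. After an isotopy, for $t$ near any given value, $L$ is a disjoint union of arcs of the following two kinds. To each arc we attach a polynomial $p$ in $\zeta$.
\begin{itemize}
\item A \emph{strand} is a graph $\zeta=\zeta_0(t)$. We put $p=\zeta-\zeta_0(t)$.
\item A \emph{cap} is a parabola $\{Y=0,\ X^2=t'\}$, where $X+iY=\zeta'=\zeta-\zeta_0$, $\zeta_0$ is constant, and $t'=\pm(t-t_0)$. We put $p=\zeta'^2-t'$.
\end{itemize}
These polynomials are pairwise coprime, and their degrees add up to at most $k$. Let $\mathcal P$ be the space of real harmonic polynomials in $\zeta$ of degree less than $\alpha$ whose coefficients are smooth in $t$ and compactly supported in the interior of $\Theta$.

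\medskip
\noindent\textbf{Interpolation:} For each smooth function $f$ near $L$, there is an element of $\mathcal P$ with the same $1$-jet as $f$ along $L$. If $f$ depends smoothly on $w$, so does this element, for $w$ near $0$.

By a partition of unity in $t$, we may work near one level. Along a strand, the $1$-jet of $f$ is matched by the real part of an affine function of $\zeta$. Along a cap, the Malgrange division theorem \cite{Mal} gives
\[
f|_{Y=0}\equiv\sum_{i=0}^3c_iX^i\ \bmod\ (X^2-t')^2,\qquad
\partial_Yf|_{Y=0}\equiv d_0+d_1X\ \bmod\ (X^2-t'),
\]
with coefficients that are smooth in $(t,w)$. The $1$-jet of $f$ is then matched by $\re\sum c_i\zeta'^i+\im(d_0\zeta'+d_1\zeta'^2/2)$. Finally, combine the arcs by the Chinese remainder theorem modulo the polynomials $p^2$.

\medskip
\noindent\textbf{The leading term:} Near a cap consider the function
\[
\im\big(\zeta'^3/3-t'\zeta'\big)=Y\big(X^2-t'-Y^2/3\big).
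\]
It vanishes on the cap and is Morse--Bott along it. On the two adjacent strands its $2$-jet is that of $\re(qp^2)$, with $q=\mp i\sqrt{t'}$. Extend $q$ to a nowhere vanishing complex function on the rest of $L$. Adding a full turn to the argument of $q$ rotates the positive line of the Hessian by $\pi$. So we can make this line orientable along every component.

Use the Chinese remainder theorem modulo the polynomials $p^3$, and a partition of unity in $t$. We obtain $V\in\mathcal P$ such that
\[
U_0=\re\zeta^\alpha+h(0,t)+V
\]
has these $2$-jets along $L$. The critical set of $U_0$ is compact and lies in the interior of $\CC\times\Theta$, because $\deg V<\alpha$ and $\partial_th(0,t)>0$.

We may assume that the critical points outside $L$ are nondegenerate. Indeed, let $(\zeta_1,t_1)\notin L$, and let $\Pi$ be the product of the polynomials $p$ for $t$ near $t_1$, using only strands unless $t_1$ is a critical level. Then $\Pi(\zeta_1,t_1)\ne0$. Consider the functions
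\[
\chi(t)\re\big(\Pi^3\cdot(a(\zeta-\zeta_1)+b(t-t_1))\big),\qquad a,b\in\CC,
\]
where $\chi$ is a bump function at $t_1$. They belong to $\mathcal P$, have zero $2$-jet along $L$, and have arbitrary differential at $(\zeta_1,t_1)$. By compactness and Sard's theorem, adding a small generic combination of finitely many of them has the desired effect. Let $\Gamma$ be the critical set of the resulting function $U_0$.

\medskip
\noindent\textbf{Higher terms:} By interpolation, choose $V_0\in\mathcal P$, smooth in $w$ and equal to $V$ at $w=0$, such that $\re\zeta^\alpha+h(w\zeta,t)+V_0$ has zero $1$-jet along $L$. For $1\le j\le J$, choose a polynomial $V_j$ in $\zeta,\bar\zeta$ of degree at most $\alpha-1+2j$ with
\[
\Delta_\zeta V_j=-\partial_t^2V_{j-1}.
\]
We take its coefficients smooth in $(t,w)$ and compactly supported in $t$. Subtracting an element of $\mathcal P$, we arrange that $V_j$ has zero $1$-jet along $L$. Put
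\[
U=\re\zeta^\alpha+h(w\zeta,t)+\sum_{j=0}^Jw^{2j}V_j,\qquad\tilde u_w(z,t)=w^\alpha U(z/w,t).
\]
Then $(\Delta_\zeta+w^2\partial_t^2)U=w^{2J+2}\partial_t^2V_J$.

We check Definition~\ref{def:approx}, with $m=\alpha$. Every monomial of $w^{\alpha+2j}V_j(z/w,t)$ carries a positive power of $w$. This gives (a). For $|z|\ge Rw$ it also gives
\[
|\nabla_z(\tilde u_w-\re z^\alpha)|\le Cw|z|^{\alpha-2},\qquad|\partial^\beta f_w|\le C_\beta w|z|^{\alpha-1+2J-|\beta|}.
\]
So (b) holds for large $R$. The function $U$ is smooth in $w$ and equals $U_0$ at $w=0$. It is constant and critical along $L$ for every $w$. Hence (c) follows from the Morse--Bott lemma with parameter $w$ and Lemma~\ref{lem:local}(i).

Apply Lemma~\ref{lem:tube}. The new form equals $d\tilde u_w$ near the rescaled link, whose components are therefore good critical circles. The pair is unchanged near the branching set, and near the point $(0,\frac74)$ of the flat segment.
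\end{proof}

\subsection{Splitting a critical circle}

\begin{proposition}\label{prop:split}
Let $(\sigma,v)$ be a nondegenerate harmonic pair with nonempty branching set $\Sigma$, let $K$ be a good critical circle, and let $\ell\ge0$. There is a nondegenerate harmonic pair $(\sigma',v')$, with $\sigma'$ arbitrarily close to $\sigma$ in $C^\ell$, whose branching set is the union of $\Sigma$ and two parallel copies of $K$. The two pairs agree near all zeros of $v$ outside a thin tube around $K$.
\end{proposition}

The proof uses a solvability result in the plane. Let $\mathcal J$ be the flat line bundle on $\CC\setminus\{\pm1\}$ with monodromy $-1$ about both points, trivialized outside $[-1,1]$. Near $\pm1$ write $\omega=\zeta\mp1$. Let $\F^m_p$ be the space of smooth sections $F(\zeta,t)$ of $\mathcal J$, with $t\in S^1$, such that
\begin{itemize}
\item $F=\re(\omega^pa)$ near $\zeta=\pm1$, for a smooth complex function $a$;
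\item $|\partial_t^l\partial_{\zeta,\bar\zeta}^\beta F|\le C_{l,\beta}|\zeta|^{m-|\beta|}$ for large $|\zeta|$.
\end{itemize}
The map $\zeta=\cosh(\xi+i\eta)$ identifies sections of $\mathcal J$ with functions on the cylinder $\RR\times\RR/2\pi\ZZ$ that are odd under $(\xi,\eta)\mapsto(-\xi,-\eta)$.

\begin{lemma}\label{lem:plane}
If $m>2$ is not an integer, then $\Delta_\zeta\colon\F^m_{3/2}\to\F^{m-2}_{1/2}$ is surjective.
\end{lemma}

\begin{proof}
We have $\Delta_\zeta(\omega^{3/2}a)=\omega^{1/2}(6+4\omega\partial)\bar\partial a$. The operator $(6+4\omega\partial)\bar\partial$ is surjective on formal power series in $\omega,\bar\omega$. By Borel's lemma, we may therefore assume that the right-hand side vanishes to infinite order at $\pm1$.

On the cylinder the equation becomes $\Delta W=\tilde F$, where $\tilde F$ is smooth, odd and $O(e^{m|\xi|})$ with all derivatives. Since $m$ is not an integer, Fourier series in $\eta$ give an odd solution with the same growth, depending smoothly on $t$. At the two branch points $W$ is harmonic to infinite order, so its Taylor series is the real part of an odd power series in $\omega^{1/2}$. Thus
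\[
W=\re(A_\pm(t)\omega^{1/2})+\re(\omega^{3/2}a)
\]
with $a$ smooth. The four functions
\[
\xi,\qquad\sinh\xi\cos\eta,\qquad\cosh\xi\sin\eta,\qquad\cosh2\xi\sin2\eta
\]
are odd, harmonic and $O(|\zeta|^2)$. Their differentials at the pair of points $(0,0)$ and $(0,\pi)$ span $\RR^2\oplus\RR^2$. Subtracting a combination of them removes $A_\pm$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
The normal Hessian of $u$ is trace-free, and its eigenlines are orientable. So there are Fermi coordinates $(z,t)$ on a tube $T$ around $K$ in which
\[
\sigma=\Id+O(|z|),\qquad u=b(t)\re z^2+O(|z|^3),\qquad b>0 .
\]
We take $T$ so thin that $|du|\ge C^{-1}|z|$, and we put $(\sigma_w,v_w)=(\sigma,v)$.

In the coordinates $(\zeta,t)$ the conductivity becomes a tensor $\sigma^w$ that is smooth in $w$ and equals $\operatorname{diag}(1,1,0)$ at $w=0$. Its Taylor coefficients in $w$ are polynomial in $\zeta,\bar\zeta$, and
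\begin{equation}\label{eq:expansion}
\dv(\sigma^wd\,\cdot\,)=\Delta_\zeta+wL_1+w^2L_2+\cdots,
\end{equation}
where $L_i$ raises the order of growth in $\zeta$ by at most $i-2$. The new branching circles will be $\{\zeta=\pm1\}$.

\medskip
\noindent\textbf{Adapted coordinates:} Near each of these circles we choose
\[
\phi=\omega+\sum_{i=1}^Jw^i\phi_i(\bar\omega,t),
\]
with $\phi_i$ polynomial in $\bar\omega$ and $\phi_i(0,t)=0$, such that $\sigma^w(d\phi,d\phi)$ is a smooth multiple of $\phi$ up to $O(w^{J+1})$. To find the $\phi_i$, work with power series in $w$ whose coefficients are polynomials in $\omega,\bar\omega$, and reduce modulo $\phi$ by substituting $\omega=-\sum w^i\phi_i$. At order $w^i$ the condition says that $4\,\partial\phi_i/\partial\bar\omega$ equals a polynomial in $\bar\omega$ determined by the earlier terms. This can be solved.

Choose diffeomorphisms supported in $\{|\zeta|<2\}$, smooth in $w$ and equal to the identity at $w=0$, which turn $\phi$ into the coordinate $\omega$ near each circle. We keep the notation \eqref{eq:expansion} in the new coordinates. The function $\dv(\sigma^wd(\omega^{3/2}a))$ equals $\frac34\omega^{-1/2}\sigma^w(d\omega,d\omega)a$ plus $\omega^{1/2}$ times a smooth function. Therefore
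\begin{equation}\label{eq:mapping}
L_i\colon\F^m_{3/2}\to\F^{m+i-2}_{1/2}\qquad(1\le i\le J).
\end{equation}

\medskip
\noindent\textbf{The approximate solution:} The leading term is
\[
U_0=\re\,2\!\int_1^\zeta\!\sqrt{\zeta^2-1}\,d\zeta=\tfrac12\sinh2\xi\cos2\eta-\xi .
\]
It is harmonic, and its differential vanishes only at $\pm1$. There it has the form $\re(\omega^{3/2}a)$ with $a\ne0$. At infinity it equals $\re\zeta^2+O(\log|\zeta|)$.

Let $\chi_\infty$ vanish for $|\zeta|\le2$ and equal $1$ for $|\zeta|\ge3$. Put
\[
U=\chi_\infty w^{-2}u(w\zeta,t)+\sum_{j=0}^Jw^jW_j,\qquad W_0=b(t)\big(U_0-\chi_\infty\re\zeta^2\big)\in\F^{3/2}_{3/2}.
\]
Since $u$ is harmonic, the first term of $U$ contributes an error that is smooth in $w$ and supported in $\{2\le|\zeta|\le3\}$. The total error vanishes at order $w^0$. Suppose that $W_i\in\F^{i+3/2}_{3/2}$ has been chosen for $i<j$. By \eqref{eq:mapping}, the equation at order $w^j$ prescribes $\Delta_\zeta W_j$ in $\F^{j-1/2}_{1/2}$. Lemma~\ref{lem:plane} gives a solution $W_j\in\F^{j+3/2}_{3/2}$.

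Let $\tilde u_w$ be $w^2U$, written in the original coordinates. We check Definition~\ref{def:approx}, with $m=2$ and $\Gamma=\{\zeta=\pm1\}$. For $|z|\ge3w$, the growth of the $W_j$ and Taylor's theorem give
\[
|\partial^\beta(\tilde u_w-u)|\le C_\beta w^{1/2}|z|^{3/2-|\beta|},\qquad|\partial^\beta f_w|\le C_\beta w^{1/2}|z|^{J+1/2-|\beta|}.
\]
This proves (a), and (b) for large $R$. Away from $\Gamma$, we have $U\to bU_0$ and the error is $O(w^{J+1})$.

Near $\Gamma$ we have $U=\re(\omega^{3/2}a)$, where $a$ is smooth in $w$ and nowhere zero. The error is $\re(\omega^{-1/2}E)$ with $E$ smooth in $(\omega,t,w)$. The Taylor coefficients of $E$ in $w$ up to order $J$ contribute zero to this real part. We may discard them, so that $E=O(w^{J+1})$. In the coordinate $\omega a^{2/3}$, Lemma~\ref{lem:local}(ii) provides the tensor required in (c).

Now apply Lemma~\ref{lem:tube}. Near each new circle, the potential is a constant multiple of $\re\omega^{3/2}$ for a smooth complex defining function $\omega$, and it is harmonic for a smooth metric. In Donaldson's expansion \cite{Don}, the coefficient of $z^{1/2}$ therefore vanishes and the coefficient of $z^{3/2}$ vanishes nowhere. So the new form is nondegenerate.
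\end{proof}

\subsection{Applications}
We use Donaldson's deformation theorem \cite[Theorem~1]{Don} in the following form. Let $v$ be a nondegenerate $\ZT$-harmonic $1$-form on a closed oriented manifold $(M,g)$, with branching set $\Sigma$ and class $[v]\in H^1(M\setminus\Sigma;\I)$. Then every metric $C^\infty$-close to $g$ and every class close to $[v]$ determine a nondegenerate form in that class. Its branching set is close to $\Sigma$, and it depends continuously on the data.

\begin{proof}[Proof of Theorem~\ref{thm:realize}]
Enumerate the link types of trunk at most $k$ as $L_1,L_2,\dots$, and let $(\sigma_0,v_0)$ be given by Proposition~\ref{prop:background}. Given $(\sigma_{j-1},v_{j-1})$, apply Proposition~\ref{prop:critical} to $L_j$, and then apply Proposition~\ref{prop:split} to each of its components. We obtain a nondegenerate pair $(\sigma_j,v_j)$ that again has a flat segment. Its branching set $\Sigma_j$ is the union of $\Sigma_{j-1}$ and two parallel copies of each component of $L_j$. The new components lie in a ball, which we take disjoint from $\Sigma_{j-1}$ and from the earlier balls. Choosing one copy of each component gives a sublink of $\Sigma_j$ isotopic to $L_j$.

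At each step, $\sigma_j$ can be taken arbitrarily close to $\sigma_{j-1}$ in any given $C^\ell$ norm. We choose the steps so small that the $\sigma_j$ converge smoothly to a conductivity which, for every $j$, lies in the neighbourhood of $\sigma_j$ given by Donaldson's theorem. Let $g$ be the corresponding metric. For each $j$, it carries a nondegenerate form whose branching set is isotopic to $\Sigma_j$.
\end{proof}

Theorems~\ref{thm:bound} and~\ref{thm:realize} together prove Theorem~\ref{thm:main}, and so answer Question~\ref{q}.

\begin{corollary}\label{cor:examples}
Let $M$ be a closed connected oriented three-manifold.
\begin{enumerate}
\item A family of torus knots $T(p,q)$, with $p,q\ge2$, occurs in the singular sets of one metric on $M$ if and only if $\min(p,q)$ is bounded on it. In particular, every metric excludes infinitely many knots.
\item There is a metric on $M$ for which every connected sum of two-bridge knots is a component of a nondegenerate branching set.
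\end{enumerate}
\end{corollary}

\begin{proof}
A meridionally small knot has trunk equal to twice its bridge number \cite{Oza}. This gives $\trunk T(p,q)=2\min(p,q)$. Two-bridge knots have trunk $4$, and the trunk of a connected sum is the maximum of the trunks of its summands \cite{DZ}. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:dimension}
Every closed connected oriented three-manifold has a smooth metric whose space of nondegenerate $\ZT$-harmonic $1$-forms contains an embedded ball of every finite dimension.
\end{corollary}

\begin{proof}
Take the metric constructed in the proof of Theorem~\ref{thm:realize}. The link $\Sigma_j$ is split by $j$ disjoint spheres. The line bundle $\I$ is trivial on each sphere, and nontrivial on each of the complementary pieces. The Mayer--Vietoris sequence therefore gives $\dim H^1(M\setminus\Sigma_j;\I)\ge j$. Apply Donaldson's theorem with the metric fixed and the class varying in a small closed ball. Distinct classes give distinct forms.
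\end{proof}

\end{document}
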